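\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\bf Proof:}\ }
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\head}[1]{\medskip\noindent$\bullet$ {\bf #1}\par\medskip}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ptl}{\partial}
\newcommand{\cL}{{\cal L}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cG}{{\cal G}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\title{Weinstein Conjecture and Almost Existence\\ without GW Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
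\begin{document}
\maketitle

\section{Introduction}

The aim of this paper is to find closed orbits of four dimensional Hamiltonian systems without a contact type condition and without any supply of holomorphic curves. Liu and Tian proved in [LiuT] that a separating hypersurface of contact type has a closed characteristic if some Gromov-Witten invariant with constraints on both of its sides is nonzero. In dimension four we replace all of these hypotheses by a single cohomological condition, which cannot be omitted. We also sharpen their theorem in every dimension. We begin with some notation.

Let $(V,\Omega)$ be a symplectic manifold and $S\subset V$ a closed hypersurface. All data are $C^\infty$. A {\em thickening} of $S$ is an embedded neighborhood $U=I\times S\subset V$, where $I$ is a compact interval and $S$ is the level $S_0$ of the family $S_s=\{s\}\times S$. The function $s$ has a Hamiltonian vector field $X$, given by $\iota_X\Omega=-ds$. Its closed orbits are the closed characteristics of the levels. Let
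$$T(s)\in(0,\infty]$$
be the least period of a closed orbit on $S_s$, with $T(s)=\infty$ if there is none. This function is lower semicontinuous. If $S$ is of contact type, the Liouville flow gives a thickening whose levels have conjugate characteristic foliations. The Weinstein conjecture [W] for $S$ then amounts to the finiteness of one value of $T$.

A real cohomology class is {\em rational up to scale} if it is a real multiple of a rational class. The zero class is included. Our main result is the following.

\begin{theorem}\label{main}
Let $(V,\Omega)$ be any symplectic $4$-manifold, and let $S$ be a closed connected hypersurface such that $[\Omega|_S]\in H^2(S,{\bf R})$ is rational up to scale. Then for every thickening of $S$ and almost every $s\in I$, the level $S_s$ carries a closed orbit.

Moreover, $T$ is locally integrable on the interior of $I$ with at most one point removed. No point has to be removed if $[\Omega|_S]\neq0$.
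\end{theorem}

Nothing is assumed about $V$ outside $U$, and $S$ need not separate. The theorem has the following consequences.

\begin{theorem}\label{ham}
Let $(V,\Omega)$ be a symplectic $4$-manifold with $[\Omega]$ rational up to scale, and let $H:V\to{\bf R}$ be smooth and proper. Then $H^{-1}(s)$ carries a non-constant closed orbit for almost every $s\in H(V)$.
\end{theorem}

This covers every exact symplectic $4$-manifold, the cotangent bundle of every closed surface with any magnetic term, the standard $4$-torus, and every projective surface with its Fubini-Study form.

\begin{cor}\label{small}
In an arbitrary symplectic $4$-manifold, the conclusion of Theorem \ref{main} holds if $b_1(S)\le1$, or if the inclusion of $S$ is null-homotopic.
\end{cor}

Fish and Hofer asked whether almost existence holds near every hypersurface which is isotopic to one in a small ball [FH, Question 1.5]. By Corollary \ref{small} the answer in dimension four is yes.

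Theorem \ref{main} is sharp in two respects. Without the condition on $[\Omega|_S]$ it is false: on Zehnder's irrational tori [Z], and in Usher's examples [U], which include the K3 surface, one has $T\equiv\infty$. Also, ``almost every'' cannot be changed to ``every'', since the horocycle flow occurs on one level of a magnetic flow on a hyperbolic surface [G].

In arbitrary dimension we prove the following.

\begin{theorem}\label{high}
Let $U=I\times S$ be a thickening in a symplectic manifold $V$, and let $e>0$. Suppose that for every $\Omega$-compatible $J$ there is a compact $J$-holomorphic curve, of any genus and of area at most $e$, which meets every level and has no boundary in $U$. Then
$$\int_IT(s)\,ds\le e.$$
If the curves are closed and of class $A$, then almost every $S_s$ carries a non-empty finite family of closed orbits with total homology class $A\cap[S_s]\in H_1(S_s,{\bf Z})$, and the total periods $\ell(s)$ satisfy $\int_I\ell\,ds\le\Omega(A)$.

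This applies when $V$ is closed, some GW invariant of class $A$ and any genus is nonzero, and one of the following holds:

\noindent (i) $S$ separates $V$, and two of the constraints lie on opposite sides of $U$;

\noindent (ii) $A\cap[S]\ne0$.
\end{theorem}

Theorem 1.1 of [LiuT] is the existence statement in case (i) for $S$ of contact type.

We now recall earlier work. Viterbo [V] proved the Weinstein conjecture in ${\bf R}^{2n}$. Hofer and Zehnder [HZ] and Struwe [St] then removed the contact condition and obtained closed orbits on almost every level. Hofer and Viterbo [HV] brought in holomorphic spheres, and Liu and Tian extended their method to GW invariants of all genera. Lu [Lu] turned this into bounds for capacities, which give almost existence under the hypothesis of [LiuT]. Fish and Hofer [FH, Theorem 2] obtained almost existence from curves of bounded area and bounded genus crossing the levels. They applied it to exact four dimensional cobordisms whose convex boundary is $S^3$, is overtwisted, or contains an essential sphere [FH, Theorem 3]. In ${\bf R}^4$, Prasad [P] found two closed orbits on almost every level. All of these results depend on the manifold surrounding $S$.

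In dimension four there is a second line of work, which does not. Taubes [T1] proved the Weinstein conjecture for all closed contact $3$-manifolds by means of the Seiberg-Witten equations. Hutchings and Taubes [HT1] treated stable hypersurfaces other than torus bundles, and rational mapping tori are treated in [CPZ]. These results need the contact or stable condition in order to bound the energy of the solutions. For a general exact volume preserving flow of nonzero helicity, the method gives an invariant measure which need not come from a closed orbit [T2], [EPT].

Theorem \ref{main} needs neither kind of hypothesis. It contains the existence theorem of [T1] and the almost existence part of [FH, Theorem 3]. Theorem \ref{high} is a more modest step. Its proof uses the adiabatic stretching of [FH], removes the genus bound required there, and controls the periods and the homology class. (For homological conclusions in the contact case, compare [SZ].) We do not remove the GW hypothesis in dimension greater than four.

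To prove Theorem \ref{main}, we consider Taubes's equations on all levels at once. They depend on two parameters, a large number $r$ and the level $s$. A solution $x$ has an energy $M(x)\ge1$, and at most one solution, up to gauge, is called trivial. These notions, and the Main Assumption to which Theorem \ref{main} reduces, are given in Sections \ref{sw} and \ref{est}. Under that assumption we prove two theorems.

\begin{theorem}\label{cpt}
There is a constant $C$ with the following property. If $s\in I$, $r_n\to\infty$, and $x_n$ is a non-trivial solution with parameters $(r_n,s)$, then $T(s)\le C\liminf M(x_n)$.
\end{theorem}

\begin{theorem}\label{bound}
Let $I'$ be a compact interval in the interior of $I$. There is a constant $C$ and, for every large $r$, a function $m_r\ge0$ with $\int_{I'}m_r\,ds\le C$, such that for almost every $s\in I'$ some non-trivial solution $x$ with parameters $(r,s)$ has $M(x)\le m_r(s)$.
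\end{theorem}

Theorem \ref{main} follows from these by Fatou's lemma.

Theorem \ref{cpt} is a version of Taubes's convergence theorem, for which we give a short proof. The new point is Theorem \ref{bound}. We study a min-max value $c(r,s)$ of the action, and show in effect that
$$-\ptl_sc\ge\tfrac12M-C,\qquad|\ptl_rc|\le Cr^{-9/8}M.$$
If $r$ is regarded as time, these inequalities say that $c$ propagates across the levels with speed at most $Cr^{-9/8}$. This speed is integrable. Hence the oscillation of $c$ over $I'$ stays bounded as $r\to\infty$, and so does the integral of $M$.

Several ingredients are borrowed. The min-max construction and the two bounds for the Chern-Simons integral come from [T1]. Kutluhan and Taubes [KT] differentiated the action along the slices of a symplectic $S^1\times S$. Monotone perturbations are used as in [LeeT] and [CPZ]. The use of a monotone min-max function to get bounds for almost every parameter is Struwe's idea [St].

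Sections \ref{sw} and \ref{est} contain the equations and the estimates. Theorem \ref{cpt} is proved in Section \ref{comp}. We construct $c$ in Section \ref{floer} and finish the four dimensional case in Section \ref{ae}. The last section proves Theorem \ref{high} and is independent of the others.

\section{Seiberg-Witten Equations}\label{sw}

In this section we fix the assumption which is in force until the end of Section \ref{ae}, and we write down the equations.

On $U$ write $\Omega=ds\wedge\lambda_s+\omega_s$, where $\lambda_s$ and $\omega_s$ are forms on $S$. Then
\begin{equation}\label{str}
d\omega_s=0,\qquad\ptl_s\omega_s=d\lambda_s,\qquad\lambda_s(X)=1,\qquad\iota_X\omega_s=0.
\end{equation}
Thus $\omega_s=\omega_0+d\mu_s$ with $\mu_s=\int_0^s\lambda_t\,dt$. We orient $S$ by $\lambda_s\wedge\omega_s$.

If $\omega_0$ is exact, the {\em helicity} of the level $S_s$ is $h(s)=\int_S\mu\wedge\omega_s$, where $\mu$ is any primitive of $\omega_s$. Since $h'(s)=2\int_S\lambda_s\wedge\omega_s>0$, it vanishes at most once. Its zero is the point removed in Theorem \ref{main}. That theorem is local in $s$, so after shrinking and translating $I$ we may make the following assumption.

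\head{Main Assumption}

One of the following holds:

\noindent (a) $\omega_0$ is exact and $h$ has no zero on $I$;

\noindent (b) $[\omega_0]$ is nonzero and rational up to scale.

\medskip

From now on $r$ is large, and $\|\cdot\|$ is the $L^2$-norm. The letter $C$ denotes a positive constant which may change from line to line. Like the constants in $O(\cdot)$, it does not depend on $r$, on $s\in I$, or on the solution.

\head{Spinors}

Choose a smooth family of metrics $g_s$ on $S$ with $|\lambda_s|=1$ and $*\lambda_s=\omega_s$. Then $X$ is dual to $\lambda_s$ and is divergence free. We describe a spin$^c$ structure $\fs$ by a Hermitian bundle $\mathbb S$ of rank two and a smooth family of Clifford multiplications $\rho_s$. We use the convention $\rho(e^1)\rho(e^2)\rho(e^3)=1$ of [KM], and often omit the index $s$.

For a real $1$-form $v$, the endomorphism $\sigma(v)=-i\rho(v)$ is Hermitian. Define a real $1$-form $q(\psi)$ by $\la q(\psi),v\ra=\la\sigma(v)\psi,\psi\ra$. Then
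$$|q(\psi)|=|\psi|^2,\qquad\sigma(q(\psi))\psi=|\psi|^2\psi.$$
Let $E$ be the $(+1)$-eigenbundle of $\sigma(\lambda)$. We write $\psi=\alpha+\beta$ with $\alpha\in E$ and $\beta\in E^\perp$. Note that $q(\alpha)=|\alpha|^2\lambda$.

In case (a) we fix $\fs$ with $c_1(\fs)$ torsion, and put $r_0=0$. In case (b) there are infinitely many $\fs$ with
$$\pi c_1(\fs)=r_0[\omega_0]\in H^2(S,{\bf R})\quad\mbox{for some }r_0>0.$$
Only one spin$^c$ structure has trivial $E$, and only finitely many have nonzero unperturbed monopole Floer homology [KM, Proposition 3.1.1]. We fix an $\fs$ as above which is not among these exceptions.

In both cases, fix a connection $B_0$ on $\det\mathbb S$ with $\frac i2F_{B_0}=r_0\omega_0$. A real $1$-form $b$ determines the spin$^c$ connection $\nabla$ which induces $B_0-2ib$ on $\det\mathbb S$. Its Dirac operator is $D_b=D_0+\sigma(b)$. With $G=r_0\omega_0+db$, we have the standard identities
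\begin{equation}\label{weit}
D_b^2=\nabla^*\nabla-\sigma(*G)+\tfrac14{\rm scal},\qquad\dv q(\psi)=2\,{\rm Re}\la-iD_b\psi,\psi\ra.
\end{equation}

If $E$ is non-trivial, put $\nu_s=0$. If $E$ is trivial, which happens only in case (a), choose unit sections $\psi^0_s$ of $E$ smoothly in $s$. The map $v\mapsto\sigma(v)\psi^0$ is an isometry onto the real orthogonal complement of $i\psi^0$. Since $q(\psi^0)=\lambda$ is divergence free, (\ref{weit}) shows that $D_0\psi^0$ lies in this complement. So there is a unique $1$-form $\nu_s$ with $D_{\nu_s}\psi_s^0=0$.

\head{The action}

For $p=(r,s)$ put $\varpi_p=r\omega_s+d\nu_s$. For a configuration $x=(b,\Psi)$ put $Q=\int b\wedge db$ and
$$\cL_p(x)=\tfrac12Q+\int b\wedge(r_0\omega_0-\varpi_p)+\tfrac12\int\la D_b\Psi,\Psi\ra.$$
This is the Chern-Simons-Dirac functional of [KM] for the metric $g_s$, perturbed by the closed form $\varpi_p$. Its gradient is
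$$\grad\cL_p=\left(*(G-\varpi_p)+\tfrac12q(\Psi),\ D_b\Psi\right).$$
A {\em solution} is a critical point. In terms of $\psi=(2r)^{-1/2}\Psi$ the equations are
\begin{equation}\label{SW}
*G=r(\lambda-q(\psi))+*d\nu,\qquad D_b\psi=0.
\end{equation}
If $E$ is trivial, then $(b,\psi)=(\nu,\psi^0)$ solves (\ref{SW}). A solution is called {\em trivial} if it is gauge equivalent to this one. If $E$ is non-trivial, no solution is called trivial.

We work with the normalized action
\begin{equation}\label{act}
\cA_p=\frac{\cL_p}{r-r_0}=-\int b\wedge\omega_s+\frac{\cR_s}{r-r_0},
\end{equation}
where
$$\cR_s=\tfrac12Q-\int(r_0\mu_s+\nu_s)\wedge db+\tfrac12\int\la D_b\Psi,\Psi\ra.$$
The function $\cR_s$ is gauge invariant. The action is invariant under the group $\cG_0$ of gauge transformations $g:S\to S^1$ with $[g]\cup[\omega_0]=0$. In case (a) this is the whole gauge group. In case (b) the quotient is ${\bf Z}$, and its generator shifts the action by a nonzero constant.

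For fixed $(b,\Psi)$, (\ref{str}) gives
\begin{equation}\label{der}
\ptl_r\cA=-\frac{\cR_s}{(r-r_0)^2},\qquad\ptl_s\cA=-\int\lambda_s\wedge db+\frac{\ptl_s\cR_s}{r-r_0}.
\end{equation}
The $s$-derivative of $\nabla$ has order zero and does not depend on $b$. Therefore
\begin{equation}\label{dR}
|\ptl_s\cR_s|\le C\left(\|db\|_{L^1}+\|\Psi\|\,\|\nabla\Psi\|+\|\Psi\|^2\right).
\end{equation}

\head{The index}

Let $\cH_{p,x}$ be the extended Hessian of $\cL_p$ at $x$ [KM, Section 12.3]. It is a self-adjoint elliptic operator on $1$-forms, functions and spinors. At $(b,0)$ it is the direct sum of $D_b$ and an operator which depends only on $g_s$. The difference $\cH_{p,(b,\Psi)}-\cH_{p,(b,0)}$ has order zero and is bounded pointwise by $C|\Psi|$.

Let $\nul(x)$ be the dimension of its kernel. Let $\ind(x)$ be the net number of eigenvalues which become negative along a path from a fixed base point to $(p,x)$. This is well defined because the space of pairs $(p,x)$ is contractible. A gauge transformation $g$ changes $\ind$ by $\pm\la[g]\cup c_1(\fs),[S]\ra$, so $\ind$ is $\cG_0$-invariant. We will use the following semicontinuity.
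\begin{equation}\label{semi}
\parbox{0.85\textwidth}{Under a small change of the operator, the interval $[\ind,\ind+\nul]$ is replaced by a subinterval.}
\end{equation}

\section{Estimates for Solutions}\label{est}

The estimates of this section are modeled on those of [T1] and [T2]. We give proofs because $\lambda$ is not a contact form here and because we need uniformity in $s$.

\begin{lemma}\label{apriori}
There is a constant $C_0$ such that $w=1+C_0/r-|\psi|^2\ge0$ for every solution. Define the energy $M$ and a $1$-form $\theta$ by
$$M=1+r\int_Sw,\qquad\theta=q(\psi)-|\psi|^2\lambda.$$
Then $1\le M\le Cr$, and the following hold:

\smallskip
\noindent (i) $|\nabla^j\psi|\le C(j)\,r^{j/2}$ and $|\nabla^jG|\le C(j)\,r^{1+j/2}$ for all $j\ge0$;

\noindent (ii) $\|\nabla\psi\|^2+r^2\|\beta\|^2+r\|\nabla\beta\|^2\le CM$;

\noindent (iii) $X(w)=\dv\theta$ and $r^2\|\theta\|^2+r\|\nabla\theta\|^2\le CM$;

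\noindent (iv) $\|db\|_{L^1}\le CM$ and $|\int\lambda\wedge db-M|\le CM^{1/2}$;

\noindent (v) $|Q|\le Cr^{2/3}M^{4/3}$.
\end{lemma}

\pf
By (\ref{weit}) and (\ref{SW}),
\begin{equation}\label{boch}
\nabla^*\nabla\psi+r|\psi|^2\psi-r(\alpha-\beta)=O(|\psi|).
\end{equation}
Pair this with $\psi$ at a maximum of $|\psi|$. We get $|\psi|^2\le1+C_0/r$, and hence $|G|\le Cr$.

In the metric $rg_s$ the equations (\ref{SW}) have coefficients which are uniformly bounded with all derivatives, and $\psi$ and $G$ are bounded. Elliptic regularity in a Coulomb gauge on unit balls gives (i).

Integrating (\ref{boch}) against $\psi$ gives
$$\|\nabla\psi\|^2\le r\int|\psi|^2(1-|\psi|^2)+C\le CM.$$
The covariant derivatives of the projection to $E^\perp$ do not depend on $b$. Applying this projection to (\ref{boch}), we obtain
$$\nabla^*\nabla\beta+r(1+|\psi|^2)\beta=O(|\nabla\psi|+1).$$
Hence $\|\nabla\beta\|^2+r\|\beta\|^2\le CM^{1/2}\|\beta\|\le\frac r2\|\beta\|^2+CM/r$. This proves (ii).

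By (\ref{weit}) we have $\dv q(\psi)=0$, which is the identity in (iii). Next, $\theta=q(\psi)-q(\psi-\beta)-|\beta|^2\lambda$ is quadratic in $(\psi,\beta)$, and each term has a factor $\beta$. By (i),
$$|\theta|\le C|\beta|,\qquad|\nabla\theta|\le C(|\nabla\beta|+r^{1/2}|\beta|).$$
So (iii) follows from (ii).

The first equation of (\ref{SW}) reads $*db=rw\lambda-r\theta+O(1)$. Together with $w\ge0$ and (iii), this gives (iv).

Finally, $Q$ depends only on the coexact part of $b$, whose $L^3$-norm is at most $C\|db\|_{L^{3/2}}$ by the Sobolev inequality. Thus
$$|Q|\le C\|db\|_{L^{3/2}}^2\le C\|db\|_{L^\infty}^{2/3}\|db\|_{L^1}^{4/3},$$
which gives (v).
\QED

The next lemma is Taubes's spectral flow estimate. In the contact case, the exponent $3/2$ and the approach through the eta invariant appear in [CS].

\begin{lemma}\label{sf}
There is a universal constant $\kappa\neq0$ such that every solution, reducible or not, satisfies
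$$\nul(x)+\Big|\ind(x)-\kappa\Big(Q+2r_0\int b\wedge\omega_0\Big)\Big|\le Cr^{3/2}.$$
\end{lemma}

\pf
We have $D_b^2\ge\nabla^*\nabla-Cr$. By Kato's inequality the heat kernel of $\nabla^*\nabla$ is dominated by the scalar heat kernel. Therefore
\begin{equation}\label{heat}
\Tr e^{-D_b^2/r}\le Cr^{3/2}.
\end{equation}
Along the path $(b,t\Psi)$, $0\le t\le1$, the Hessian differs from $\cH_{p,(b,0)}$ by an operator of norm at most $C'r^{1/2}$. By (\ref{heat}) and Weyl's law, $\cH_{p,(b,0)}$ has $O(r^{3/2})$ eigenvalues in $[-C'r^{1/2},C'r^{1/2}]$. Only these can reach zero. So $\nul(x)$ and $\ind(x)-\ind(b,0)$ are $O(r^{3/2})$.

Up to a bounded error, $\ind(b,0)$ is given by twice the complex spectral flow of the path $D_{tb}$. By the index theorem of [APS], this spectral flow equals
$$\pm\frac1{8\pi^2}\int b\wedge(db+2r_0\omega_0)+O\big(|\eta(D_b)|+\dim\ker D_b+1\big),$$
with a universal sign. The kernel is controlled by (\ref{heat}). It remains to bound
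$$\eta(D_b)=\pi^{-1/2}\int_0^\infty t^{-1/2}\Tr\big(D_be^{-tD_b^2}\big)\,dt.$$
An eigenvalue $\zeta$ contributes at most $e^{-\zeta^2/r}$ to the part $t\ge1/r$. So this part is $O(r^{3/2})$ by (\ref{heat}).

The part $t\le1/r$ equals the same integral over $0<t\le1$ for the Dirac operator $D'=r^{-1/2}D_b$ of the metric $rg_s$. By [BF, Theorem 2.4], the pointwise trace of $D'e^{-tD'^2}$ is $O(t^{1/2})$. The constant is that of a remainder in the local heat expansion. It depends only on a lower bound for the injectivity radius and on bounds for finitely many derivatives of the curvatures of the metric and the connection. These bounds are uniform by Lemma \ref{apriori} (i). Since $rg_s$ has volume $O(r^{3/2})$, the lemma follows.
\QED

\begin{lemma}\label{triv}
Suppose that $E$ is trivial. There are $\delta_0\in(0,1)$ and $k_0\in{\bf Z}$ such that for all large $r$ and all $s$:

\noindent (i) a solution with $|1-|\alpha||+|\beta|\le\delta_0$ everywhere is trivial;

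\noindent (ii) the trivial solution has $\nul=0$ and $\ind=k_0$.
\end{lemma}

\pf
In (i), choose the gauge in which $\alpha$ is a positive multiple of $\psi^0$. Then $b=\nu+a$ and $\psi=\psi^0+\sigma(v)\psi^0$, with real $1$-forms $a,v$ and $|v|\le\delta_0$. We have
$$q(\psi)=\lambda+2v+O(|v|^2),$$
$$D_\nu(\sigma(v)\psi^0)=-\sigma(*dv)\psi^0-i(d^*v)\psi^0+O(|v|).$$
So the curvature equation, and the part of the Dirac equation orthogonal to $i\psi^0$, give
$$*da=-2rv+O(r|v|^2),\qquad*dv=a+O(|v|+|a||v|).$$
Since $\int a\wedge dv=\int da\wedge v$, we get
$$\|a\|^2+2r\|v\|^2\le C\|a\|\,\|v\|+C\delta_0\big(\|a\|^2+r\|v\|^2\big).$$
If $\delta_0$ is small and $r$ is large, this forces $a=v=0$.

Now take a solution of the linearized equations at $(\nu,\psi^0)$. After an infinitesimal gauge transformation it has the form $(a,\sigma(v)\psi^0)$. It satisfies the same relations without the quadratic terms, so it vanishes. Thus the trivial solution is irreducible and non-degenerate, and its extended Hessian is invertible. This operator depends continuously on $(r,s)$, so its index is constant.
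\QED

\section{Compactness}\label{comp}

In this section we prove Theorem \ref{cpt}. Passing to a subsequence, we may assume that $M(x_n)\to M_\infty<\infty$. By Lemma \ref{apriori}, we may also assume that the measures $r_nw_n\,d{\rm vol}$ converge weakly to a positive measure $m$ with $m(S)\le M_\infty$, and that $r_n\theta_n$ converges weakly in $L^2$ to a $1$-form $\Theta$.

We use flow boxes with coordinates $(t,z)\in{\bf R}\times{\bf R}^2$ in which $X=\ptl_t$. They can be chosen so that $g_s$ is uniformly equivalent to the Euclidean metric.

\medskip
\noindent Step I. {\em There are points $y_n$ with $w_n(y_n)\ge1/C$ for large $n$.}

Let $\varepsilon_n=\max|\beta_n|$. Since $|\nabla\beta_n|\le Cr_n^{1/2}$, Lemma \ref{apriori} (ii) gives
$$\varepsilon_n^5r_n^{-3/2}\le C\|\beta_n\|^2\le CM(x_n)r_n^{-2}.$$
So $\varepsilon_n\to0$. If $E$ is non-trivial, let $y_n$ be a zero of $\alpha_n$. If $E$ is trivial, Lemma \ref{triv} (i) and the bound $|\alpha_n|^2\le1+C_0/r_n$ give a point with $|\alpha_n(y_n)|\le1-\delta_0/2$. The claim follows in both cases. We may assume that $y_n\to y$.

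\medskip
\noindent Step II. {\em For small $\tau>0$, the orbit segment $\{|t|\le\tau\}$ through $y$ has $m$-measure at least $\tau/C$.}

Take a flow box centered at $y$, and write $y_n=(t_n,z_n)$. Since $|dw_n|\le Cr_n^{1/2}$, we have $w_n(t_n,\cdot)\ge1/C$ on a disc $\Delta_n$ of radius $r_n^{-1/2}/C$ about $z_n$. Put
$$\phi_n(t)=r_n\int_{\Delta_n}w_n(t,z)\,dz.$$
Then $\phi_n(t_n)\ge1/C$. By the Cauchy-Schwarz inequality and Lemma \ref{apriori} (iii),
$$|\phi_n(t)-\phi_n(t_n)|\le Cr_n^{1/2}|t-t_n|^{1/2}\|X(w_n)\|\le C\big(|t-t_n|\,M(x_n)\big)^{1/2}.$$
So $\phi_n\ge\frac12\phi_n(t_n)$ on $[-\tau,\tau]$, if $\tau$ is small and $n$ is large. The tubes $[-\tau,\tau]\times\Delta_n$ shrink to the segment, and the claim follows. The admissible size of $\tau$ depends on $M_\infty$, but $C$ does not.

\medskip
\noindent Step III. {\em The restriction of $m$ to any orbit is a constant multiple of $dt$.}

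The identity $X(w_n)=\dv\theta_n$ passes to the limit as
$$\int X(f)\,dm=\int\la df,\Theta\ra\,d{\rm vol},\qquad f\in C^\infty(S).$$
In any flow box take $f=\phi(t)\chi((z-z_0)/\varepsilon)$, where $\phi$ and $\chi$ have compact support and $\chi(0)=1$. As $\varepsilon\to0$, the left side tends to $\int_{\{z=z_0\}}\phi'(t)\,dm$. Since $z$ is two dimensional, $\|df\|$ stays bounded, while the volume of the support of $f$ tends to zero. As $\Theta\in L^2$, the right side tends to zero. This proves the claim on $\{z=z_0\}$. The constants agree on overlapping segments, so it holds on the whole orbit.

\medskip
By Steps II and III, we have $m\ge dt/C$ along the entire orbit of $y$. Since $m(S)\le M_\infty$, this orbit is closed and has period at most $CM_\infty$. This proves Theorem \ref{cpt}.
\QED

\section{Floer Homology and the Min-max Function}\label{floer}

In this section we select a critical value $c(p)$ of $\cA_p$ and compute its derivatives.

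\subsection{Monopole Floer Homology}

We use the following results of Kronheimer and Mrowka, with integer coefficients.

\medskip
\noindent (F1) {\em Perturbations} [KM, Sections 10--12, 15]. For each metric there is a Banach space of gauge invariant functions $f$, the tame perturbations. Its norm can be chosen so that $\sup|f|\le\|f\|$. For generic $f$, the functional $\cL_p+f$ is regular enough to define Floer homology. If $f_n\to0$, any sequence of critical points of $\cL_p+f_n$ has a subsequence which converges modulo gauge to a solution, and the Hessians converge too.

\medskip
\noindent (F2) {\em Complexes} [KM, Sections 14, 22, 29, 30]. In case (a) there are two ${\bf Z}$-graded complexes, $\check C$ and $\hat C$. In both of them each irreducible critical point modulo gauge is a generator, and its degree is the index of its perturbed Hessian. Each reducible critical point contributes a tower of generators. Their degrees are at least $\ind-C$ in $\check C$, and at most $\ind+C$ in $\hat C$.

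In case (b) we have $[G-\varpi_p]=(1-r/r_0)\pi c_1(\fs)$ with $r>r_0$, so the perturbation is negatively monotone. For small $f$ there are no reducibles and there is one complex, graded modulo the divisibility of $c_1(\fs)$. We unroll it to a periodic ${\bf Z}$-graded complex, generated by the critical points modulo $\cG_0$ and graded by $\ind$.

In both cases there are finitely many generators in each degree.

\medskip
\noindent (F3) {\em Non-vanishing.} In case (a), both complexes have nonzero homology in infinitely many degrees [KM, Corollary 35.1.3].

In case (b), the homology fits in an exact triangle with the unperturbed Floer homology of $\fs$ and the group $\overline{HM}_*(S,\fs,c_b)$ of a balanced perturbation [KM, Theorems 31.1.1 and 31.5.1]; compare [LeeT, Corollary 1.5]. The first of these two groups vanishes by our choice of $\fs$. The second is nonzero for every closed oriented $3$-manifold and every non-torsion $\fs$, by [CPZ]; see [CPPZ, Theorem 7]. So the homology is nonzero.

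\medskip
\noindent (F4) {\em Continuation} [KM, Sections 23--26, 31]. Let $p(t)$ be a path from $p$ to $p'$ which is constant outside $[0,1]$. Let $f_t$ be a family of perturbations which equals $f$ for $t\le-1$, vanishes on $[0,1]$, and equals $f'$ for $t\ge2$. Consider the Seiberg-Witten equations on ${\bf R}\times S$ for the metric $dt^2+g_{s(t)}$, perturbed by $f_t$ and by the self-dual part of $\varpi_{p(t)}$. In temporal gauge they read
\begin{equation}\label{flow}
\dot x=-\grad(\cL_{p(t)}+f_t)(x)+(0,Z_t\Psi),\qquad|Z_t|\le C|\dot s(t)|.
\end{equation}
The endomorphism $Z_t$ comes from the variation of the metric [KM, Section 4.5]. For generic $f_t$ these equations define a chain map of degree zero which induces an isomorphism on homology. Its matrix entry between two irreducible generators counts the solutions of (\ref{flow}) which join them.

For this use of continuation maps see also [HT2] in case (a), and [LeeT] and [CPZ] in case (b). We only need short paths. For them, (\ref{energy}) below gives the energy bound on which the construction rests.

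\subsection{The Min-max Function}

In case (a), a reducible solution has $db=\varpi_p$. So $Q=r^2h(s)+O(r)$, and Lemma \ref{sf} gives
$$\ind=\kappa h(s)r^2+O(r^{3/2}),\qquad\nul=O(r^{3/2}).$$
We use the complex $\check C$ if $\kappa h>0$ on $I$, and $\hat C$ if $\kappa h<0$.

In both cases (a) and (b), fix a degree $k$ in which the homology is nonzero. If $E$ is trivial, choose $k\ne k_0$. From now on constants may depend on $k$. By (F1), (F2) and (\ref{semi}), there is an $R$ such that for each $p\in[R,\infty)\times I$ and all sufficiently small generic $f$, every generator of degree $k$ is irreducible. For such $p$ and $f$ put
$$c(p,f)=\min_z\ \max_{x\in z}\ \frac{(\cL_p+f)(x)}{r-r_0}.$$
Here $z$ runs over the cycles of degree $k$ which are not boundaries, and $x$ runs over the generators which occur in $z$.

\begin{pro}\label{minmax}
The limit $c(p)=\lim_{f\to0}c(p,f)$ exists and is locally Lipschitz on $[R,\infty)\times I$. The set
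$$K(p)=\{\mbox{solutions }x\ |\ \cA_p(x)=c(p),\ \ind(x)\le k\le\ind(x)+\nul(x)\}$$
is non-empty and contains no trivial solution.
\end{pro}

\pf
We restrict $p$ to a compact rectangle, and write $L$ for constants which depend on it. By (\ref{weit}), every configuration satisfies
\begin{align*}
\|\grad\cL_p\|^2={}&\|G-\varpi_p\|^2+\|\nabla\Psi\|^2+\tfrac14\int|\Psi|^4\\
&+\int\Big(\tfrac14{\rm scal}\,|\Psi|^2-\la*\varpi_p,q(\Psi)\ra\Big).
\end{align*}
Hence
$$\|db\|^2+\|\nabla\Psi\|^2+\|\Psi\|^2\le L\big(1+\|\grad\cL_p\|^2\big).$$
Since $|Q|\le C\|db\|^2$, it follows from (\ref{der}) and (\ref{dR}) that $|\ptl_r\cA|$ and $|\ptl_s\cA|$ have a bound of the same form.

Join $p$ to a nearby $p'$ by a path with $|\dot p|\le2|p-p'|$. On $[0,1]$, a solution of (\ref{flow}) satisfies
\begin{align}
\frac d{dt}\cA_{p(t)}(x(t))&\le-\frac{\|\grad\cL_{p(t)}\|^2}{r(t)-r_0}+L|p-p'|\big(1+\|\grad\cL_{p(t)}\|^2\big)\nonumber\\
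&\le-\frac{\|\grad\cL_{p(t)}\|^2}{2(r(t)-r_0)}+L|p-p'|,\label{energy}
\end{align}
provided that $|p-p'|$ is small. Outside $[0,1]$, equation (\ref{flow}) is the downward gradient flow of $\cL_{p(t)}+f_t$. So there this function grows at a rate of at most $\sup|\ptl_tf_t|$. We take for $f_t$ an arbitrarily small generic change of the family obtained by cutting off $f$ and $f'$.

It follows that in degree $k$ the continuation map raises the normalized action by at most $L(|p-p'|+\|f\|+\|f'\|)$. It sends non-bounding cycles to non-bounding cycles. By symmetry,
$$|c(p,f)-c(p',f')|\le L\big(|p-p'|+\|f\|+\|f'\|\big).$$
This proves the first statement.

Next let $f_n\to0$. The value $c(p,f_n)$ is attained at a generator $x_n$ of degree $k$. By (F1), a subsequence converges after gauge transformations. Since the actions of the $x_n$ are bounded, these transformations lie in finitely many cosets of $\cG_0$. So a subsequence converges modulo $\cG_0$, and its limit lies in $K(p)$ by (\ref{semi}). The last assertion follows from Lemma \ref{triv} (ii), since $k\ne k_0$.
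\QED

The solutions in $K(p)$ may be degenerate, and need not vary continuously with $p$. They still compute the derivatives of $c$.

\begin{pro}\label{deriv}
Let $p(t)$ be a smooth path such that $c(p(t))$ is differentiable at $t=0$. Then there is an $x\in K(p(0))$ with
$$\frac d{dt}\Big|_{t=0}c(p(t))=\frac d{dt}\Big|_{t=0}\cA_{p(t)}(x).$$
\end{pro}

\pf
Put $p=p(0)$. Take nonzero $t_n\to0$ and $x_n\in K(p(t_n))$. By Lemma \ref{apriori} (i) and the argument just given, we may assume that $x_n$ converges smoothly to some $x=(b,\Psi)\in K(p)$. After gauge transformations close to the identity, $x_n$ lies in the Coulomb slice $\{(b',\Psi')\,|\,d^*(b'-b)=0\}$.

We use the \L ojasiewicz-Simon inequality [FM, Theorem 1]. It says that if a real analytic function $\Phi$ on a Hilbert space has a Fredholm Hessian at a critical point $x$, then there are $L,\delta>0$ with
$$|\Phi(x')-\Phi(x)|\le L\|d\Phi(x')\|^{1+\delta}\quad\mbox{for all $x'$ near $x$.}$$
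Complete the slice in the Sobolev norm $L^2_{1/2}$. Since $L^2_{1/2}\subset L^3$, the function $\cA_p$ is a continuous cubic polynomial on this space. Its Hessian at $x$ is a compact perturbation of a multiple of $*d\oplus D_b:L^2_{1/2}\to L^2_{-1/2}$, which is Fredholm on the slice. So the inequality applies.

As $x_n$ is critical for $\cA_{p(t_n)}$ and converges smoothly, we have $\|\grad\cA_p(x_n)\|\le L|t_n|$. Therefore $\cA_p(x_n)-\cA_p(x)=o(t_n)$, and
$$c(p(t_n))-c(p)=\cA_{p(t_n)}(x_n)-\cA_p(x_n)+o(t_n).$$
Divide by $t_n$ and let $n\to\infty$.
\QED

\section{Almost Existence and Weinstein Conjecture}\label{ae}

In this section we prove Theorem \ref{bound} and deduce the four dimensional results. The following lemma is the main estimate.

\begin{lemma}\label{key}
There are positive constants $C_1$ and $C_2$ such that every $x\in K(r,s)$ with $r\ge R$ satisfies
$$C_1-\ptl_s\cA(x)\ge\tfrac12M(x),\qquad|\ptl_r\cA(x)|\le\tfrac12C_2\,r^{-9/8}M(x).$$
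\end{lemma}

\pf
Recall that $\Psi=(2r)^{1/2}\psi$. By (\ref{dR}) and Lemma \ref{apriori},
$$|\ptl_s\cR_s|\le C(M+rM^{1/2}+r)\le CrM^{1/2}.$$
So (\ref{der}) and Lemma \ref{apriori} (iv) give $-\ptl_s\cA\ge M-CM^{1/2}$. This implies the first inequality.

Since $D_b\Psi=0$, we have $|\cR_s|\le C(|Q|+M)$, and hence
\begin{equation}\label{dr}
|\ptl_r\cA|\le Cr^{-2}(|Q|+M).
\end{equation}
We first use this crudely. Lemma \ref{apriori} gives $|Q|+M\le Cr^2$. So $|\ptl_rc|\le C$ almost everywhere by Proposition \ref{deriv}, and $|c(r,s)|\le Cr$. By (\ref{act}) we get $|\int b\wedge\omega_s|\le Cr$. The integrals $\int b\wedge\omega_s$ and $\int b\wedge\omega_0$ differ by $\int\mu_s\wedge db=O(M)$, so $|\int b\wedge\omega_0|\le Cr$ as well.

Now $|\ind(x)-k|\le\nul(x)$, and Lemma \ref{sf} yields $|Q|\le Cr^{3/2}$. Combining this with Lemma \ref{apriori} (v), we obtain
$$|Q|\le C\big(r^{3/2}\big)^{1/4}\big(r^{2/3}M^{4/3}\big)^{3/4}=Cr^{7/8}M.$$
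Inserting this in (\ref{dr}) proves the second inequality.
\QED

\noindent{\bf Proof of Theorem \ref{bound}:}

Put $F(r,s)=C_1s-c(r,s)$. Fix $r\ge R$. By Proposition \ref{deriv} and Lemma \ref{key}, for almost every $s$ there is an $x\in K(r,s)$ with
\begin{equation}\label{mon}
M(x)\le2\,\ptl_sF(r,s).
\end{equation}
In particular $F$ is increasing in $s$. We take $m_r=2\,\ptl_sF(r,\cdot)$. The solution $x$ is non-trivial by Proposition \ref{minmax}, so it remains to bound the integral of $m_r$.

Write $I'=[s_-,s_+]$, and define
$$\tilde s_\pm(r)=s_\pm\pm8C_2r^{-1/8}.$$
There is an $R_1\ge R$ such that both curves stay in $I$ for $r\ge R_1$. Apply Proposition \ref{deriv} to the path $(r,\tilde s_+(r))$. For almost every $r\ge R_1$ there is an $x\in K(r,\tilde s_+(r))$ with
$$\frac d{dr}F(r,\tilde s_+(r))=-\ptl_r\cA(x)-C_2r^{-9/8}\big(C_1-\ptl_s\cA(x)\big).$$
Both terms are evaluated at the same solution, so the right side is at most zero by Lemma \ref{key}. Since $F$ is locally Lipschitz, $F(r,\tilde s_+(r))$ is non-increasing. In the same way $F(r,\tilde s_-(r))$ is non-decreasing. Therefore, for all $r\ge R_1$,
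\begin{align*}
\tfrac12\int_{I'}m_r\,ds&\le F(r,\tilde s_+(r))-F(r,\tilde s_-(r))\\
&\le F(R_1,\tilde s_+(R_1))-F(R_1,\tilde s_-(R_1)).
\end{align*}
The last expression does not depend on $r$.
\QED

\noindent{\bf Proof of Theorem \ref{main}:}

As explained in Section \ref{sw}, it is enough to show under the Main Assumption that $T$ is integrable on every $I'$ as above. Let $r$ run through the large integers. By Theorems \ref{cpt} and \ref{bound}, we have $T(s)\le C\liminf_rm_r(s)$ for almost every $s\in I'$. Fatou's lemma gives
$$\int_{I'}T\,ds\le C\liminf_r\int_{I'}m_r\,ds<\infty.$$
\QED

\noindent{\bf Proof of Theorem \ref{ham} and Corollary \ref{small}:}

The regular values of a proper smooth function $H$ form an open set of full measure. Over a compact interval of regular values in $H(V)$, each component of the preimage is a thickening, with $s$ equal to $H$ up to a constant. The restriction of $[\Omega]$ to a level is rational up to scale. So Theorem \ref{main} gives Theorem \ref{ham}.

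If $b_1(S)\le1$, then $H^2(S,{\bf R})$ has dimension at most one, and all of its classes are rational up to scale. If the inclusion of $S$ is null-homotopic, then $\Omega|_S$ is exact. This gives the corollary.
\QED

\section{Higher Dimensional Case}

In this section we prove Theorem \ref{high}. The almost complex structures and the area estimate in Step II follow Fish and Hofer [FH]. We take limits of the one dimensional slices of the curves and not of the curves themselves, so the genus plays no role.

On $U$ write $\Omega=ds\wedge\lambda+\omega$, where $\lambda=\iota_{\ptl_s}\Omega$. Let $\xi=\ker ds\cap\ker\lambda$, and let $\Pi$ be the projection to $\xi$ along $\ptl_s$ and $X$. Fix an $\omega$-compatible complex structure on $\xi$. For $\varepsilon>0$, extend it over $U$ by $J_\varepsilon(\varepsilon\ptl_s)=X$, and then to an $\Omega$-compatible $J_\varepsilon$ on $V$.

Put $a=s/\varepsilon$, and give $U$ the metric $da^2+\lambda^2+\omega(\cdot,J_\varepsilon\cdot)$. In the coordinate $a$, this metric and $J_\varepsilon$ have bounded geometry uniformly for $\varepsilon\le1$, and $|d\lambda|\le C$.

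Let $u=u_\varepsilon$ be a curve given by the hypothesis. We discard its constant components, which affects only finitely many levels. All integrals below are taken over the part of the curve in $U$. The area form is the sum of the non-negative forms $u^*(da\wedge\lambda)$ and $u^*\omega$, and
$$\varepsilon\int u^*(da\wedge\lambda)+\int u^*\omega\le e.$$

\noindent Step I. {\em Upper bounds for the slices.}

For a regular value $s$, let $\Gamma_s=u^{-1}(S_s)$, oriented as the boundary of the part below it. This is a finite union of loops. Since $\lambda\circ J_\varepsilon=da$, the form $\lambda$ is positive on them. Put
$$\ell_\varepsilon(s)=\int_{\Gamma_s}u^*\lambda,\qquad\ell^\perp_\varepsilon(s)=\int_{\Gamma_s}|\Pi\,du|,\qquad\delta_\varepsilon(s)=\int_{u^{-1}([s-\varepsilon,s+\varepsilon]\times S)}u^*\omega.$$
The coarea formula and Fubini's theorem give
$$\int_I\ell_\varepsilon\,ds\le e,\qquad\int_I\delta_\varepsilon\,ds\le2\varepsilon e.$$
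With the Cauchy-Schwarz inequality we also get
$$\int_I\ell_\varepsilon^\perp\,ds\le\varepsilon\Big(\int u^*(da\wedge\lambda)\Big)^{1/2}\Big(\int u^*\omega\Big)^{1/2}\le\varepsilon^{1/2}e.$$
Let $\varepsilon$ run through the sequence $4^{-n}$. Then $\ell^\perp_\varepsilon$ and $\delta_\varepsilon$ tend to zero almost everywhere. By Fatou's lemma, $\ell=\liminf\ell_\varepsilon$ satisfies $\int_I\ell\,ds\le e$.

Fix $s$ in the interior of $I$ which is a regular value for all of these curves, and for which $\ell(s)<\infty$ and $\ell^\perp_\varepsilon(s),\delta_\varepsilon(s)\to0$. Almost every $s$ has these properties.

\medskip
\noindent Step II. {\em We have $\ell(s)>0$.}

For $0\le t\le1$, let $N(t)$ be the area of the curve in $\{|a-s/\varepsilon|\le t\}$. By Stokes' theorem, every regular slice in this region has $\lambda$-length at most $\ell_\varepsilon(s)+CN(t)$. Integrating in $a$, we get
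$$N(t)\le2\ell_\varepsilon(s)+\delta_\varepsilon(s)+C\int_0^tN(t')\,dt'.$$
Gronwall's inequality gives $N(1)\le C(\ell_\varepsilon(s)+\delta_\varepsilon(s))$. On the other hand, the curve passes through a point of $S_s$. So $N(1)\ge1/C$ by the monotonicity lemma [Si]. Hence $\ell(s)\ge1/C$.

\medskip
\noindent Step III. {\em Convergence of the slices.}

Pass to a subsequence with $\ell_\varepsilon(s)\to\ell(s)$. Parametrize each loop $\gamma$ of $u|_{\Gamma_s}$ so that $\lambda(\dot\gamma)=1$. Then
$$\dot\gamma=X+\Pi\dot\gamma,\qquad\sum_\gamma\int|\Pi\dot\gamma|=\ell^\perp_\varepsilon(s)\to0.$$
There is a $\tau>0$ such that, for small $\varepsilon$, every loop of $\lambda$-length at most $\tau$ lies in a flow box. Such a loop is contractible in $S_s$. The differential of the flow coordinate integrates to zero over it, so its $\lambda$-length is at most $C\int|\Pi\dot\gamma|$. Thus the total $\lambda$-length of these short loops tends to zero.

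By Step II there is at least one other loop, and there are at most $(\ell(s)+1)/\tau$ of them. By Gronwall's inequality they converge uniformly, along a subsequence, to closed orbits of $X$, possibly repeated or multiply covered. These orbits have total period $\ell(s)$. Their total homology class is that of $u|_{\Gamma_s}$, which is $A\cap[S_s]$ if the curve is closed and of class $A$. In that case we may take $e=\Omega(A)$. Since $T\le\ell$ almost everywhere, the first two assertions of Theorem \ref{high} follow.

\medskip
Finally, a nonzero GW invariant gives, for every compatible $J$, a connected stable $J$-holomorphic map of class $A$ which meets the given constraint cycles. In case (i) it meets every level because it is connected. In case (ii) it does so because $A\cap[S_s]\ne0$. This completes the proof of Theorem \ref{high}.
\QED

\end{document}
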